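\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{choice}[theorem]{\indent\sc Choice}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Ht}{\mathrm{H}}
\newcommand{\Le}{\mathrm{L}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\bp}{\boldsymbol{v}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mult}{\operatorname{mult}}

\title{Linear independence of exponential and hypergeometric values,\\ and logarithms of elliptic periods}
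\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all algebraic numbers $\alpha$ and $\lambda\neq0,1$, the three numbers $e^{\alpha}$, ${}_2F_1(\frac12,\frac12;1;\lambda)$ and ${}_2F_1(-\frac12,\frac12;1;\lambda)$ are linearly independent over $\Qb$. The functions involved are arithmetic Gevrey series of two different orders, and no smallness condition is imposed on $\lambda$. It follows that the logarithm of the arithmetic-geometric mean of two distinct positive algebraic numbers is transcendental. So are the logarithms of the non-zero periods of an elliptic curve with complex multiplication, and the Faltings height of such a curve. We also obtain a measure that is polynomial in the height. The proof combines Pad\'e-type approximations in two variables with a zero estimate at the Galois conjugates of a large number of isogenous curves.
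\end{abstract}

\section{Introduction}

A generalized hypergeometric series ${}_pF_q$ with rational parameters is an arithmetic Gevrey series of order $p-q-1$ in the sense of Y.~Andr\'e \cite{An3}. In \cite{DHK}, S.~David, N.~Hirata-Kohno and M.~Kawashima gave one construction of Pad\'e approximants that yields linear independence results in each of the cases $p<q+1$, $p=q+1$ and $p>q+1$. Their results have two limits, which are shared by the general theory. A given statement only involves series of one order, and when $p=q+1$ the points must be very close to the origin.

In this article we remove both limits for the most classical functions of the first two cases: the exponential ${}_0F_0$, and the pair
\begin{equation}\label{FG}
F(\lambda)={}_{2}F_{1}\biggl(\begin{matrix}\tfrac12,\tfrac12\\ 1\end{matrix}\biggm|\lambda\biggr),\qquad
G(\lambda)={}_{2}F_{1}\biggl(\begin{matrix}-\tfrac12,\tfrac12\\ 1\end{matrix}\biggm|\lambda\biggr)\enspace.
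\end{equation}
Up to the factor $2/\pi$, these are the complete elliptic integrals of the first and second kind. They are the functions of the worked example in \cite[Section~6.1]{DHK}.

\medskip

When $p<q+1$, the Siegel--Shidlovsky theorem, in the form given by F.~Beukers \cite{Beu}, accounts for the algebraic relations among values at algebraic points.

When $p=q+1$ we have $G$-functions, and little is known at a general algebraic point. The pair \eqref{FG} is an exception, because its values are periods of elliptic curves divided by $\pi$. Their transcendence theory goes back to Th.~Schneider \cite{Sch}. G.~V.~Chudnovsky \cite{Ch1} proved that $F(\lambda)$ and $G(\lambda)$ are algebraically independent for algebraic $\lambda\ne0,1$, and Andr\'e \cite{An2} gave a proof by $G$-function methods. Yu.~Nesterenko \cite{Nes} showed that the nome of the curve is algebraically independent of these two numbers.

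When the two cases are mixed, one expects that a number which is a value of both an $E$-function and a $G$-function is algebraic (see \cite{FR1}). For the functions considered here, the expected independence is part of the elliptic extensions of Schanuel's conjecture, for which we refer to C.~Bertolin and M.~Waldschmidt \cite{BW}. The analytic subgroup theorem of G.~W\"ustholz \cite{Wu} gives the transcendence of \emph{exponentials} of periods, such as $e^{\omega}$. It does not apply to their \emph{logarithms}, or to products such as $e\,\omega$. As far as we know, even the irrationality of $e\cdot F(1/2)$ and of $\log F(1/2)$ was open.

\medskip

Our proof lets the exponential and the pair $(F,G)$ depend on two independent variables $z$ and $\lambda$. We construct an integer polynomial $P(z,\lambda,x,y)$ whose restriction to the hypersurface
\[
xF(\lambda)+yG(\lambda)=e^{z}
\]
vanishes to high order along $z=\lambda=0$. A linear relation among our three numbers is an algebraic point of this hypersurface. One such point does not suffice for a contradiction, and we use two further observations.

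First, an isogeny of prime degree $p$ carries the relation to a new algebraic point. This point has degree $O(p)$ and logarithmic height $O(\log p)$, and its $\lambda$-coordinate is exponentially small in $p$. The primes $p$ of size $X$ thus supply about $X^2$ conjugate points, at all of which Liouville's inequality forces $P$ to vanish.

Second, differentiation in the direction of $z$ has a negligible arithmetic cost. We can therefore make $P$ vanish in this direction to an order about $X$ times its degree in $z$. This additional factor $X$ is what brings the vanishing into conflict with a zero estimate.

\medskip

Several ingredients come from earlier work. Treating the coefficients of the relation as variables $x,y$, subject to the adjoint differential system, is a form of the graded Pad\'e approximations of Chudnovsky \cite{Ch2}, developed by W.~Zudilin \cite{Zu} and by S.~Fischler and T.~Rivoal \cite{FR2}. Evaluating an auxiliary function at isogenous curves close to the cusp is the idea behind the proof of the Mahler--Manin conjecture by K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert \cite{BDGP}. The zero estimate follows the pattern of P.~Philippon's \cite{Ph}.

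\section{Notations and main results}\label{main}

We regard $\Qb$ as a subfield of $\C$. For $\bb=(\beta_1,\ldots,\beta_n)\in\Qb^n$, we write $\h(\bb)$ for the absolute logarithmic Weil height of the projective point $(1:\beta_1:\cdots:\beta_n)$, and we put $\Ht(\bb)=e^{\h(\bb)}$. The length $\Le(P)$ of a polynomial $P$ is the sum of the absolute values of its coefficients.

For $\lambda\in\C\setminus\{0,1\}$, the symbol $(F(\lambda),G(\lambda))$ denotes the value of the pair \eqref{FG} after analytic continuation along any one path in $\C\setminus\{0,1\}$ that starts near the origin.

\begin{theorem}\label{thm1}
Let $\alpha\in\Qb$ and $\lambda\in\Qb\setminus\{0,1\}$. Then the three numbers
\[
e^{\alpha},\qquad
{}_{2}F_{1}\biggl(\begin{matrix}\tfrac12,\tfrac12\\ 1\end{matrix}\biggm|\lambda\biggr),\qquad
{}_{2}F_{1}\biggl(\begin{matrix}-\tfrac12,\tfrac12\\ 1\end{matrix}\biggm|\lambda\biggr)
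\]
are linearly independent over $\Qb$.
\end{theorem}

Next we state the result in terms of periods, together with a measure. Let $\wp$ be a Weierstrass function with algebraic invariants $g_2,g_3$. Let $\omega$ be a non-zero period of $\wp$, and $\eta$ the corresponding quasi-period.

\begin{theorem}\label{thm2}
Let $\alpha\in\Qb$. Then $\pi e^{\alpha}$, $\omega$ and $\eta$ are linearly independent over $\Qb$.

Moreover, there are positive numbers $\kappa$ and $C(1),C(2),\ldots$, depending only on $\alpha$, $\wp$ and $\omega$, such that
\[
\Bigl|\beta_1\frac{\omega}{\pi}+\beta_2\frac{\eta}{\pi}-e^{\alpha}\Bigr|\ \ge\ C(d)\,\Ht(\bb)^{-\kappa(d\log 2d)^{16}}
\]
for every $d\ge1$ and every $\bb=(\beta_1,\beta_2)\in\Qb^2$ with $[\Q(\bb):\Q]\le d$.
\end{theorem}

In other words, every logarithm of a non-zero element of $\Qb\,\omega/\pi+\Qb\,\eta/\pi$ is transcendental. Here are some special cases. We denote by $j$ the modular invariant, and by $\Delta(\tau)=e^{2\pi i\tau}\prod_{n\ge1}(1-e^{2\pi in\tau})^{24}$ the discriminant form.

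\begin{corollary}\label{cor1}
\begin{itemize}
\item[{\rm(i)}] Let $a>b>0$ be algebraic numbers, and let $M(a,b)$ be their arithmetic-geometric mean. Then $e^{\alpha}M(a,b)$ is transcendental for every $\alpha\in\Qb$. In particular $\log M(a,b)$ is transcendental.
\item[{\rm(ii)}] For every $\tau$ in the upper half-plane and every determination of the logarithm, at least one of $j(\tau)$ and $\log\Delta(\tau)$ is transcendental.
\end{itemize}
\end{corollary}

In the case of complex multiplication the factor $\pi$ can be removed. We use the original normalization of the stable Faltings height \cite{Fa}, in which a differential $\theta$ on a complex elliptic curve has squared norm $\frac12\int|\theta\wedge\bar\theta|$.

\begin{corollary}\label{cor2}
Assume that $\wp$ has complex multiplication. Then $e^{\alpha}\omega$ is transcendental for every $\alpha\in\Qb$, and so is $\log\omega$. The stable Faltings height of an elliptic curve with complex multiplication is transcendental.
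\end{corollary}

\begin{example}
The curves with $j=1728$ and $j=0$ have periods that are algebraic multiples of $\Gamma(1/4)^2/\sqrt{\pi}$ and $\Gamma(1/3)^3/\pi$ respectively. Hence, if $\xi$ is one of
\[
\frac{\Gamma(1/4)^2}{\pi^{1/2}},\qquad \frac{\Gamma(1/4)^2}{\pi^{3/2}},\qquad \frac{\Gamma(1/3)^3}{\pi},\qquad \frac{\Gamma(1/3)^3}{\pi^2}\enspace,
\]
then $e\,\xi$, $\xi/e$ and $\log\xi$ are transcendental.
\end{example}

\begin{remark}
We do not prove that $e$ and $\omega/\pi$ are algebraically independent. The method needs a relation with a single exponential term, so it does not allow us to adjoin the number $1$ to the list in Theorem~\ref{thm1} when $\alpha\neq0$. Likewise, Corollary~\ref{cor2} does not cover the normalization of the Faltings height that differs from ours by $\frac12\log\pi$.
\end{remark}

The auxiliary polynomial is constructed in Section~\ref{pade}, and the zero estimate is proved in Section~\ref{zero}. Section~\ref{estimates} bounds the derivatives of the auxiliary polynomial. In Section~\ref{proofs} we construct the isogenous points and prove Theorem~\ref{general}, from which all the statements above follow.

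\section{Pad\'e-type approximation in two variables}\label{pade}

\subsection{Preliminaries}

We have
\[
F(\lambda)=\sum_{n\ge0}\binom{2n}{n}^{2}\Bigl(\frac{\lambda}{16}\Bigr)^{n},\qquad
G(\lambda)=\sum_{n\ge0}\frac{1}{1-2n}\binom{2n}{n}^{2}\Bigl(\frac{\lambda}{16}\Bigr)^{n}\enspace.
\]
Both series lie in $\Z[[\lambda/16]]$ and have constant term $1$, and in both the coefficient of $\lambda^n$ has modulus at most $1$. Put $w=\lambda(1-\lambda)$. Legendre's differential equations read
\begin{equation}\label{system}
\frac{d}{d\lambda}\begin{pmatrix}F\\ G\end{pmatrix}=A\begin{pmatrix}F\\ G\end{pmatrix},\qquad
A=\frac{1}{2w}\begin{pmatrix}\lambda-1&1\\ \lambda-1&1-\lambda\end{pmatrix}\enspace.
\end{equation}
We shall work with the adjoint system
\begin{equation}\label{adjoint}
\frac{d}{d\lambda}(x,y)=-(x,y)A\enspace.
\end{equation}
For every solution $(x,y)$ of \eqref{adjoint}, the function $xF+yG$ is constant. Since $A$ has trace zero, the map ${}^t(f,g)\mapsto(g,-f)$ identifies the solutions of \eqref{system} with those of \eqref{adjoint}.

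\begin{lemma}\label{indep}
The two components of a non-zero local solution of \eqref{adjoint} are algebraically independent over $\C(\lambda)$.
\end{lemma}

\begin{proof}
In a suitable basis, the monodromy group of Legendre's system is generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$. It is Zariski dense in $\mathrm{SL}_2(\C)$, so the orbit of a non-zero vector is Zariski dense in $\C^2$. Suppose that $Q(\lambda,x(\lambda),y(\lambda))=0$ identically, for a polynomial $Q$. By analytic continuation, $Q(\lambda_1,\cdot,\cdot)$ vanishes on such an orbit for every $\lambda_1\neq0,1$. Hence $Q=0$.
\end{proof}

Now regard $z,\lambda,x,y$ as indeterminates. We define two derivations of the ring $\C[z,\lambda,1/w,x,y]$ by
\begin{align*}
&\partial_1z=1,&&\partial_1\lambda=0,&&(\partial_1x,\partial_1y)=(x,y)\enspace,\\
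&\partial_2z=0,&&\partial_2\lambda=1,&&(\partial_2x,\partial_2y)=-(x,y)A\enspace.
\end{align*}
They commute. If $(x(\lambda),y(\lambda))$ solves \eqref{adjoint}, then every polynomial $P$ satisfies
\begin{equation}\label{flow}
\frac{\partial^{k+l}}{\partial z^k\,\partial\lambda^l}\,P\bigl(z,\lambda,e^zx(\lambda),e^zy(\lambda)\bigr)
=(\partial_1^k\partial_2^lP)\bigl(z,\lambda,e^zx(\lambda),e^zy(\lambda)\bigr)\enspace.
\end{equation}

Define matrices $A_l$ by $w^l(\partial_2^lx,\partial_2^ly)/l!=(x,y)A_l$.

\begin{lemma}\label{galochkin}
The entries of $A_l$ lie in $\Q[\lambda]$ and have degree at most $l$. Let $d_l$ be the least common denominator of the coefficients of $A_0,\ldots,A_l$. There is an absolute constant $c_0\ge2$ such that, for all $l\ge0$, the number $d_l$ and the lengths of the two components of $(x,y)A_l$ are at most $c_0^l$.
\end{lemma}

\begin{proof}
The matrix $A_0$ is the identity, and
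\[
(l+1)A_{l+1}=wA_l'-l\,w'A_l-(wA)A_l\enspace.
\]
This gives the assertions on degrees and lengths by induction.

The bound for $d_l$ is Galochkin's condition. By the theorem of D.~V. and G.~V.~Chudnovsky (\cite{CC}; see also \cite[Chapter~VI]{An1} and \cite[Chapter~VIII]{DGS}), this condition holds for any system having a solution whose components are $G$-functions linearly independent over $\Qb(\lambda)$. By Lemma~\ref{indep}, $(G,-F)$ is such a solution of \eqref{adjoint}.
\end{proof}

\subsection{Construction of the auxiliary polynomial}

\begin{choice}\label{param}
Let $R\ge4$ be an even integer and $D_1$ a positive integer. We put
\[
N=4R^9,\qquad T_1=R^7D_1,\qquad D_2=\lceil D_1\log T_1\rceil,\qquad T_2=RD_2\enspace.
\]
\end{choice}

The integer $R$ is fixed first, and $D_1$ is then taken large. The symbol $o(\cdot)$ refers to $D_1\to\infty$ with $R$ fixed. We shall use repeatedly that
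\begin{equation}\label{sizes}
D_1!\le T_1^{D_1}\le e^{D_2},\qquad T_1=o(D_2),\qquad T_1\log T_1=R^7D_2+o(D_2)\enspace.
\end{equation}

Consider polynomials
\begin{equation}\label{shape}
P=\sum_{a<D_1}\ \sum_{b<D_2}\ \sum_{i+j\le N}p_{a,b,i,j}\,z^a\lambda^bx^iy^j\enspace.
\end{equation}
We parametrize the hypersurface $xF+yG=e^z$ by $x=e^z(1-uG)/F$ and $y=e^zu$. The \emph{remainder} of $P$ is
\begin{align}
\mathcal{R}(z,\lambda,u)&=F^N\,P\Bigl(z,\lambda,e^z\,\frac{1-uG}{F},e^zu\Bigr)\label{remainder}\\
&=\sum p_{a,b,i,j}\;z^ae^{(i+j)z}\;\lambda^bF^{N-i}(1-uG)^iu^j\enspace.\nonumber
\end{align}
It is a power series in $z$ and $\lambda$, and a polynomial of degree at most $N$ in $u$.

\begin{proposition}\label{construction}
If $D_1$ is large enough, there is a non-zero polynomial $P$ of the form \eqref{shape}, with coefficients in $\Z$ and with $\Le(P)\le e^{6D_2}$, such that the coefficient of $z^k\lambda^lu^m$ in $\mathcal{R}$ is zero whenever $k<T_1$ and $l<T_2$.
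\end{proposition}

\begin{proof}
We have $M=(N+1)T_1T_2$ linear equations in $U=D_1D_2(N+1)(N+2)/2$ unknowns, and $U/M=(N+2)/(2R^8)>2R$. Multiply the equation of index $(k,l,m)$ by $k!\,16^l$.

The coefficient of $p_{a,b,i,j}$ is then a product of two integers. The first is the $k$-th derivative of $z^ae^{(i+j)z}$ at $0$, which is at most $T_1^{D_1}N^{T_1}$. The second is $16^l$ times the coefficient of $\lambda^lu^m$ in $\lambda^bF^{N-i}(1-uG)^iu^j$, and its modulus is at most $16^l\cdot2^N\cdot2^{l+N}$. By \eqref{sizes}, all the coefficients of the system are bounded by $e^{5RD_2}$ when $D_1$ is large.

Siegel's lemma gives a non-zero integer solution whose entries are bounded by $(Ue^{5RD_2})^{M/(U-M)}$. Since $M/(U-M)\le1/R$ and $\log U=o(D_2)$, the bound for $\Le(P)$ follows.
\end{proof}

\section{Non-vanishing of the derivatives}\label{zero}

In this section $D_1,D_2,N$ and $S$ are arbitrary positive integers. We prove the following zero estimate.

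\begin{proposition}\label{zeroest}
Assume that $S\ge24D_1$ and $D_2\ge24D_1N^2$. Let $P\in\C[z,\lambda,x,y]$ be non-zero, of degree at most $D_1$ in $z$, at most $D_2$ in $\lambda$, and at most $N$ in $(x,y)$. Let $\Sigma\subset\C^4$ be a finite set of points with $\lambda\neq0,1$ and $(x,y)\neq(0,0)$, whose $\lambda$-coordinates are pairwise distinct. Suppose that
\[
\partial_1^k\partial_2^lP(\bp)=0\qquad(\bp\in\Sigma,\ \ 0\le k\le4S,\ \ 0\le l\le4D_2)\enspace.
\]
Then
\[
\#\Sigma\le3840\,\Bigl(\frac{D_1N^2}{S}+N\Bigr)\enspace.
\]
\end{proposition}

Let $I$ be an ideal of $\mathcal{A}=\C[X_1,\ldots,X_n]$, and let $Z$ be an irreducible component of its zero set $V(I)$, with prime ideal $\fp$. We denote by $\mult(Z,I)$ the length of $\mathcal{A}_\fp/I\mathcal{A}_\fp$. The first two steps recall standard upper and lower bounds for this number.

\subsection{First step}

\begin{lemma}\label{bezout}
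Suppose that $I$ is generated by polynomials of degree at most $e_i$ in $X_i$ for each $i$, where $e_i\ge1$. Let $J$ be a proper subset of $\{X_1,\ldots,X_n\}$. Then
\[
\sum_Z\mult(Z,I)\le n!\prod_{X_i\notin J}e_i\enspace,
\]
where $Z$ runs over the components of $V(I)$ for which $J$ is a transcendence basis of $\C(Z)$.
\end{lemma}

\begin{proof}
Put $K=\C(J)$ and $r=n-\#J$. The primes under consideration become maximal ideals of the polynomial ring over $K$ in the $r$ remaining variables. They are still minimal over $I$, and their local rings do not change. The sum is therefore at most the number of isolated zeros of $I$ in $\overline{K}^r$, each counted with the dimension of its local algebra.

Replace $I$ by the ideal generated by $r$ general linear combinations of the given generators. These zeros remain isolated, and their multiplicities do not decrease. By B\'ezout's inequality in $(\mathbb{P}^1)^r$ (see \cite[Section~12.2]{Fu}), the number of isolated zeros of the new system, counted with multiplicity, is at most $r!\prod_{X_i\notin J}e_i$.
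\end{proof}

\subsection{Second step}

\begin{lemma}\label{lower}
Let $Z$ be a component of $V(I)$ with prime ideal $\fp$. Let $\delta_1,\ldots,\delta_r$ be commuting derivations of $\mathcal{A}$, and suppose that $\det(\delta_if_j)\notin\fp$ for some $f_1,\ldots,f_r\in\fp$. If
\[
\delta_1^{k_1}\cdots\delta_r^{k_r}I\subset\fp\qquad(0\le k_i\le s_i)\enspace,
\]
then $\mult(Z,I)\ge(s_1+1)\cdots(s_r+1)$.
\end{lemma}

\begin{proof}
We work in $\mathcal{A}_\fp$, whose maximal ideal we denote by $\mathfrak{m}$. After a linear change of the $f_j$, we may assume that the matrix $(\delta_if_j)$ is the identity modulo $\mathfrak{m}$. Order the multi-indices $\bk$ with $0\le k_i\le s_i$ by a total order that refines the total degree.

By the Leibniz rule, $\delta^{\bk}$ maps $I\mathcal{A}_\fp$ into $\mathfrak{m}$. It also maps $f^{\bk'}\mathcal{A}_\fp$ into $\mathfrak{m}$ when $\bk'>\bk$, whereas $\delta^{\bk}f^{\bk}\equiv k_1!\cdots k_r!$ modulo $\mathfrak{m}$. Hence $f^{\bk}$ does not lie in the ideal generated by $I$ and the $f^{\bk'}$ with $\bk'>\bk$. Adjoining the $f^{\bk}$ to $I\mathcal{A}_\fp$ in decreasing order of $\bk$, we obtain a strictly increasing chain of ideals of the required length.
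\end{proof}

\subsection{Final step}

\begin{proof}[\textbf{Proof of Proposition~\ref{zeroest}}]
Put $\delta_1=\partial_1$ and $\delta_2=w\,\partial_2$. These are commuting derivations of $\C[z,\lambda,x,y]$. Neither increases the degree in $z$ or in $(x,y)$. The degree in $\lambda$ is not increased by $\delta_1$, and is increased by at most $1$ by $\delta_2$.

For $0\le m\le4$, let $I_m$ be the ideal generated by the $\delta_1^k\delta_2^lP$ with $k\le mS$ and $l\le mD_2$. Lemma~\ref{bezout} applies to each $I_m$, with $n=4$ and with the degree bounds $(D_1,5D_2,N,N)$ in $(z,\lambda,x,y)$. Since $\delta_2^l$ is a combination of $1,\partial_2,\ldots,\partial_2^l$ with coefficients in $\C[\lambda]$, we have
\[
\Sigma\subset V(I_4)\subset\cdots\subset V(I_0)\neq\C^4\enspace.
\]

Let $\bp=(z_0,\mu,x_0,y_0)\in\Sigma$. The dimensions of the five sets $V(I_m)$ at $\bp$ lie between $0$ and $3$, so two consecutive ones are equal. Hence there are $m\le3$ and a component $Z$ of $V(I_m)$ with $\bp\in Z\subset V(I_{m+1})$. The prime ideal $\fp$ of $Z$ satisfies
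\[
\delta_1^k\delta_2^lI_m\subset I_{m+1}\subset\fp\qquad(k\le S,\ l\le D_2)\enspace.
\]
We say that $\delta_i$ is \emph{tangent} to $Z$ if $\delta_i\fp\subset\fp$. In that case $Z$ contains the integral curve of $\delta_i$ through $\bp$, by Taylor's formula.

\medskip

We claim that $\lambda$ is constant on $Z$. Suppose not, and apply Lemma~\ref{bezout} with a transcendence basis that contains $\lambda$. This gives $\mult(Z,I_m)\le24D_1N^2\le D_2$. By Lemma~\ref{lower}, applied to the single derivation $\delta_2$, it follows that $\delta_2$ is tangent to $Z$. So $Z$ contains a curve $(z_0,\lambda,x(\lambda),y(\lambda))$, where $(x,y)$ is a non-zero solution of \eqref{adjoint}. By Lemma~\ref{indep}, $Z$ is the hyperplane $z=z_0$.

Then $\delta_1$ is not tangent to $Z$, and Lemma~\ref{lower} gives $\mult(Z,I_m)>S$. On the other hand, Lemma~\ref{bezout} with $J=\{\lambda,x,y\}$ gives $\mult(Z,I_m)\le24D_1\le S$. This contradiction proves the claim.

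\medskip

In particular, distinct points of $\Sigma$ give distinct varieties $Z$. Moreover $\lambda-\mu$ lies in $\fp$, and it satisfies $\delta_1(\lambda-\mu)=0$ and $\delta_2(\lambda-\mu)=w\notin\fp$. We now attach to $\bp$ a transcendence basis $J\subset\{z,x,y\}$ of $\C(Z)$.

\smallskip

\textbf{Case I}: $\delta_1$ is not tangent to $Z$. Lemma~\ref{lower} applies to the pair $(\delta_1,\delta_2)$ and gives $\mult(Z,I_m)>SD_2$. We take any $J$. By Lemma~\ref{bezout}, at most $120D_1N^2/S$ points of this type correspond to a given pair $(m,J)$.

\smallskip

\textbf{Case II}: $\delta_1$ is tangent to $Z$. Then $Z$ contains the curve $t\mapsto(z_0+t,\mu,e^tx_0,e^ty_0)$. Since $(x_0,y_0)\neq(0,0)$, we can choose $J$ to contain $z$ and one of $x,y$. Lemma~\ref{lower}, applied to $\delta_2$, gives $\mult(Z,I_m)>D_2$. By Lemma~\ref{bezout}, at most $120N$ points of this type correspond to a given pair $(m,J)$.

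\smallskip

There are at most $32$ pairs $(m,J)$, and the proposition follows.
\end{proof}

\section{Estimates}\label{estimates}

We return to Choice~\ref{param} and to the polynomial $P$ of Proposition~\ref{construction}. Throughout this section,
\begin{equation}\label{range}
0\le k\le T_1/2,\qquad 0\le l\le4D_2\enspace.
\end{equation}
With the numbers $d_l$ of Lemma~\ref{galochkin}, we put
\[
\nu_l=\prod_{i=1}^{N}d_{\lfloor l/i\rfloor},\qquad P_{k,l}=\nu_l\,\frac{w^l}{l!}\,\partial_1^k\partial_2^lP\enspace.
\]

\begin{lemma}\label{arith}
The polynomial $P_{k,l}$ has integer coefficients. Its degree is at most $D_1$ in $z$, at most $5D_2$ in $\lambda$, and at most $N$ in $(x,y)$. There is an absolute constant $c_1$ such that, for $D_1$ large enough,
\[
\nu_l\le R^{c_1D_2},\qquad\Le(P_{k,l})\le R^{c_1D_2}\enspace.
\]
\end{lemma}

\begin{proof}
We have $\partial_1^k(z^a\lambda^bx^iy^j)=\lambda^bx^iy^j\,(\tfrac{d}{dz}+i+j)^kz^a$. So $\partial_1^kP$ is again an integer polynomial of the form \eqref{shape}, and by \eqref{sizes}
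\begin{equation}\label{cheap}
\Le(\partial_1^kP)\le D_1!\,(N+1)^{T_1}\,\Le(P)\le e^{7D_2+o(D_2)}\enspace.
\end{equation}

Next consider a monomial $\lambda^bt_1\cdots t_n$, where $n\le N$ and each $t_i$ is $x$ or $y$. The Leibniz rule gives
\[
\frac{w^l}{l!}\,\partial_2^l(\lambda^bt_1\cdots t_n)
=\sum_{l_0+\cdots+l_n=l}\binom{b}{l_0}\lambda^{b-l_0}w^{l_0}\prod_{i=1}^n\frac{w^{l_i}\,\partial_2^{l_i}t_i}{l_i!}\enspace.
\]
There are at most $2^{l+N}$ terms. By Lemma~\ref{galochkin}, each has degree at most $b+l$ in $\lambda$, length at most $2^bc_0^l$, and a denominator dividing $d_{l_1}\cdots d_{l_n}$. The $i$-th largest of $l_1,\ldots,l_n$ is at most $l/i$, so $d_{l_1}\cdots d_{l_n}$ divides $\nu_l$. Finally $\nu_l\le c_0^{\,l(1+\log N)}$. Since $l\le4D_2$ and $N=4R^9$, the lemma follows.
\end{proof}

Inequality \eqref{cheap} is the precise sense in which differentiation along $\partial_1$ has a negligible cost. We now turn to the analytic estimates. Fix $\alpha\in\C$. From here on, the terms $o(D_2)$ and the meaning of ``$D_1$ large enough'' may also depend on $\alpha$. For an exponential polynomial
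\begin{equation}\label{exppol}
\psi(z)=\sum_{a<D_1}\ \sum_{s=0}^{N}\psi_{a,s}\,z^ae^{sz}\enspace,
\end{equation}
we put $\|\psi\|=\sum|\psi_{a,s}|$.

\begin{lemma}\label{expo}
We have $|\psi^{(k)}(\alpha)|\le e^{D_2+o(D_2)}\|\psi\|$. If $\psi$ vanishes to order at least $T_1$ at $0$, then
\[
|\psi^{(k)}(\alpha)|\le e^{-R^7D_2/2+D_2+o(D_2)}\|\psi\|\enspace.
\]
\end{lemma}

\begin{proof}
Since $n^a\le a!\,e^n$, we have $|\psi^{(n)}(0)|\le e^{D_2}(eN)^n\|\psi\|$ for all $n\ge0$. Put $\rho=eN|\alpha|$. Taylor's formula gives
\[
|\psi^{(k)}(\alpha)|\le e^{D_2}(eN)^k\|\psi\|\sum_{n\ge r}\frac{\rho^n}{n!}\le e^{D_2}(eN)^k\,e^{\rho}\,\frac{\rho^r}{r!}\,\|\psi\|\enspace,
\]
with $r=0$ in general and $r=T_1-k$ under the vanishing hypothesis. In the second case $T_1/2\le r\le T_1$. Both assertions now follow from \eqref{sizes} and Stirling's formula.
\end{proof}

\begin{proposition}\label{analytic}
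There is an absolute constant $c_2$ such that the following holds for $D_1$ large enough. Let $\bp=(\alpha,\mu,x_0,y_0)\in\C^4$ with $0<|\mu|\le1/8$. Put
\[
B=\max\{1,|x_0|,|y_0|\},\qquad\varepsilon=e^{-\alpha}\bigl(x_0F(\mu)+y_0G(\mu)\bigr)-1\enspace,
\]
and assume that $|\varepsilon|\le1$. Then
\[
|P_{k,l}(\bp)|\le R^{c_2D_2}B^N\Bigl(e^{-R^7D_2/2}+(3|\mu|)^{T_2}+|\varepsilon|\Bigr)\enspace.
\]
\end{proposition}

\begin{proof}
In this proof, $c$ denotes positive constants that depend only on $\alpha$. Let $\mathcal{D}$ be the disc $|\lambda-\mu|\le|\mu|/2$. On $\mathcal{D}$ we have $|F-1|\le1/3$ and $|G-1|\le1/3$, and the entries of $A$ are bounded by $2/|\mu|$.

Let $(x(\lambda),y(\lambda))$ be the solution of \eqref{adjoint} on $\mathcal{D}$ that takes the value $e^{-\alpha}(x_0,y_0)$ at $\mu$. By Gronwall's lemma, $|x|\le cB$ and $|y|\le cB$ on $\mathcal{D}$. Moreover $xF+yG=1+\varepsilon$ identically, so that
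\[
\tilde x:=\frac{1-yG}{F}=x-\frac{\varepsilon}{F}\enspace.
\]

Put $\Psi(z,\lambda)=P(z,\lambda,e^zx(\lambda),e^zy(\lambda))$. Split the remainder \eqref{remainder} as $\mathcal{R}=\mathcal{R}_1+\mathcal{R}_2$, where $\mathcal{R}_1$ collects the terms of degree less than $T_2$ in $\lambda$. Then $\Psi=\Psi_1+\Psi_2+\Psi_3$, with
\begin{align*}
\Psi_i&=F^{-N}\,\mathcal{R}_i(z,\lambda,y(\lambda))\qquad(i=1,2)\enspace,\\
\Psi_3&=P(z,\lambda,e^zx,e^zy)-P(z,\lambda,e^z\tilde x,e^zy)\enspace.
\end{align*}
For fixed $\lambda\in\mathcal{D}$, each $\Psi_i$ is a function of $z$ of the form \eqref{exppol}. By Proposition~\ref{construction}, $\Psi_1$ vanishes to order at least $T_1$ at $z=0$.

For fixed $u\in\C$, the series $\lambda^bF^{N-i}(1-uG)^iu^j$ is dominated coefficientwise by $\lambda^b(1+|u|)^N(1-\lambda)^{-N}$. The value of the latter series at $\lambda=1/2$ is at most $(2+2|u|)^N$. Since $2|\lambda|\le3|\mu|<1$ on $\mathcal{D}$, we obtain
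\[
\|\Psi_1\|\le\Le(P)(cB)^N,\qquad\|\Psi_2\|\le\Le(P)(cB)^N(3|\mu|)^{T_2}\enspace.
\]
Since $|x-\tilde x|\le2|\varepsilon|$, we also have $\|\Psi_3\|\le\Le(P)(cB)^N|\varepsilon|$. Lemma~\ref{expo} now gives, for all $\lambda\in\mathcal{D}$,
\[
\Bigl|\frac{\partial^k\Psi}{\partial z^k}(\alpha,\lambda)\Bigr|\le e^{7D_2+o(D_2)}B^N\Bigl(e^{-R^7D_2/2}+(3|\mu|)^{T_2}+|\varepsilon|\Bigr)\enspace.
\]
By \eqref{flow} and Cauchy's inequality on $\mathcal{D}$, the number $|P_{k,l}(\bp)|$ is at most this bound multiplied by $\nu_l\,|w(\mu)|^l\,(2/|\mu|)^l\le3^l\nu_l$. We conclude by Lemma~\ref{arith}.
\end{proof}

\section{Proof of main theorems}\label{proofs}

Let $E$ be an elliptic curve over $\Qb$, let $\theta_1,\theta_2$ be a basis of $H^1_{\rm dR}(E/\Qb)$, and let $\gamma\in H_1(E(\C),\Z)$ be non-zero. Put
\[
\xi_i=\frac{1}{2\pi}\int_\gamma\theta_i\qquad(i=1,2)\enspace.
\]
We also fix $\alpha\in\Qb$. The constants $c_3,c_4,\ldots$ are at least $1$ and depend only on these data. The statements of Section~\ref{main} will be deduced from the following one.

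\begin{theorem}\label{general}
There are positive numbers $\kappa$ and $C(1),C(2),\ldots$, depending only on the data above, such that
\[
|\beta_1\xi_1+\beta_2\xi_2-e^{\alpha}|\ge C(d)\,\Ht(\bb)^{-\kappa(d\log2d)^{16}}
\]
for every $d\ge1$ and every $\bb=(\beta_1,\beta_2)\in\Qb^2$ with $[\Q(\bb):\Q]\le d$.
\end{theorem}

\subsection{Isogenous points close to the origin}

Let $E_\lambda$ be the Legendre curve $s^2=t(t-1)(t-\lambda)$. The forms $dt/s$ and $(1-t)\,dt/s$ give a basis of its de Rham cohomology over $\Q(\lambda)$. For small $\lambda\neq0$, let $\gamma_\lambda$ be the primitive cycle that surrounds the segment $[0,\lambda]$. With a suitable orientation, the substitution $t=\lambda\sin^2\phi$ gives
\begin{equation}\label{periods}
\int_{\gamma_\lambda}\frac{dt}{s}=2\pi F(\lambda),\qquad\int_{\gamma_\lambda}\frac{(1-t)\,dt}{s}=2\pi G(\lambda)\enspace.
\end{equation}
Here, and in the next lemma, $F$ and $G$ are the sums of the power series.

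\begin{lemma}\label{hecke}
There is a constant $c_3$ with the following property. For every prime $p\ge c_3$ there are a number field $K_p$, an element $\mu_p\in K_p$ and a matrix $M_p\in\mathrm{GL}_2(K_p)$ such that
\begin{itemize}
\item[{\rm(i)}] $[K_p:\Q]\le c_3\,p$ and $\h(\mu_p)\le c_3\log p$;
\item[{\rm(ii)}] $0<8|\mu_p|\le e^{-p/c_3}$, and the $\mu_p$ are pairwise distinct;
\item[{\rm(iii)}] ${}^t(\xi_1,\xi_2)=M_p\cdot{}^t(F(\mu_p),G(\mu_p))$.
\end{itemize}
\end{lemma}

\begin{proof}
After multiplying $\theta_1,\theta_2$ by an integer, we may assume that $\gamma$ is primitive. Write $E(\C)\simeq\C/(\Z+\Z\tau)$ with $\operatorname{Im}\tau>0$, in such a way that $\gamma$ corresponds to $1$. Let $\mu_p$ be the value at $p\tau$ of the modular lambda function. Then $\mu_p\sim16\,e^{\pi ip\tau}$ as $p\to\infty$, which gives (ii).

We have $E_{\mu_p}(\C)\simeq\C/(\Z+\Z p\tau)$. For large $p$ the cycle $\gamma_{\mu_p}$ corresponds to $\pm1$, because in both descriptions this is the shortest non-zero period. The identity map of $\C$, or its opposite, therefore induces an isogeny $\varphi:E_{\mu_p}\to E$ of degree $p$ that sends $\gamma_{\mu_p}$ to $\gamma$.

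Let $K$ be a number field over which $E,\theta_1,\theta_2$ are defined. By the modular equation, $j(p\tau)$ has degree at most $p+1$ over $K$, and $\mu_p$ has degree at most $6$ over $\Q(j(p\tau))$. The absolute Galois group of $K(\mu_p)$ acts on $\mathrm{Hom}(E_{\mu_p},E)$, which is free of rank at most $2$, through a finite group. A finite subgroup of $\mathrm{GL}_2(\Z)$ has order at most $12$. So $\varphi$ is defined over a field $K_p\supset K(\mu_p)$ with $[K_p:K]\le72(p+1)$.

The classes $\varphi^*\theta_1,\varphi^*\theta_2$ form a basis of $H^1_{\rm dR}(E_{\mu_p}/K_p)$. Let $M_p$ express them in terms of $dt/s$ and $(1-t)\,dt/s$. Integrating over $\gamma_{\mu_p}$ and using \eqref{periods}, we get (iii).

Finally, the heights of the $j$-invariants of two elliptic curves over $\Qb$ linked by an isogeny of degree $p$ differ by $O(\log p)$. This goes back to \cite{Fa}; see \cite[Theorem~1.1]{Paz} for an explicit form. Since $j$ is a rational function of degree $6$ in $\lambda$, we have $\h(j(p\tau))=6\,\h(\mu_p)+O(1)$. This completes the proof of (i).
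\end{proof}

\begin{lemma}\label{count}
Let $X\ge\max\{c_3,2\}$, and let $\mathcal{M}_X$ be the set of all the conjugates over $\Q$ of the numbers $\mu_p$ with $X\le p\le2X$. Then
\[
\#\mathcal{M}_X\ge\frac{X^2}{c_4(\log X)^2}\enspace.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{O}$ be the set of conjugates of a non-zero algebraic number $\mu$. Since $\h(1/\mu)=\h(\mu)$, we have $\sum_{\mu'\in\mathcal{O}}\log\max\{1,1/|\mu'|\}\le\#\mathcal{O}\cdot\h(\mu)$. Summing over the orbits contained in $\mathcal{M}_X$ and using Lemma~\ref{hecke} (i) and (ii), we obtain
\[
\sum_{X\le p\le2X}\frac{p}{c_3}\le\#\mathcal{M}_X\cdot c_3\log2X\enspace.
\]
The lemma follows from Chebyshev's lower bound for the number of primes between $X$ and $2X$.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}

Fix $d\ge1$. Let $R$ be the least even integer with $R\ge C_0\,d\log2d$, where $C_0$ is a large constant that depends only on the data. By taking $C_0$ large, we can make both $R$ and $R/(d\log R)$ as large as we wish, uniformly in $d$. Put $X=R^6$.

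Let $\bb\in\Qb^2$ with $[\Q(\bb):\Q]\le d$, and put $\Lambda=\beta_1\xi_1+\beta_2\xi_2-e^{\alpha}$. We use the parameters of Choice~\ref{param}. We shall show that there is an integer $D^*$, depending only on $d$ and the data, such that
\begin{equation}\label{goal}
D_1\ge D^*\ \text{ and }\ D_2\ge N\,\h(\bb)\quad\Longrightarrow\quad|e^{-\alpha}\Lambda|\ge e^{-R^7D_2}\enspace.
\end{equation}
This implies the theorem. Indeed, we may assume $D^*$ so large that increasing $D_1\ge D^*$ by one at most doubles $D_2$. The least admissible $D_1$ then satisfies $D_2\le2N\h(\bb)+O_d(1)$, and $2NR^7=8R^{16}$.

Assume that the hypotheses of \eqref{goal} hold and that $|e^{-\alpha}\Lambda|<e^{-R^7D_2}$. In particular $\bb\neq(0,0)$. Let $P$ be the polynomial of Proposition~\ref{construction}. For each prime $p$ with $X\le p\le2X$, put
\[
(x_p,y_p)=(\beta_1,\beta_2)M_p\neq(0,0),\qquad\bp_p=(\alpha,\mu_p,x_p,y_p)\enspace.
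\]
Only finitely many matrices $M_p$ occur, and they do not depend on $\bb$. Moreover $\log|\beta_i|\le d\,\h(\bb)$ and $N\h(\bb)\le D_2$. So, if $D^*$ is large enough,
\begin{equation}\label{xy}
N\,\h(x_p,y_p)\le2D_2,\qquad\max\{1,|x_p|,|y_p|\}^N\le e^{2dD_2}\enspace.
\end{equation}

\begin{lemma}\label{vanish}
We have $P_{k,l}(\bp_p)=0$ for all $k,l$ in the range \eqref{range} and all primes $p$ with $X\le p\le2X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{hecke} (iii), $x_pF(\mu_p)+y_pG(\mu_p)=e^{\alpha}+\Lambda$. So Proposition~\ref{analytic} applies to $\bp_p$ with $\varepsilon=e^{-\alpha}\Lambda$. By Lemma~\ref{hecke} (ii),
\[
(3|\mu_p|)^{T_2}\le e^{-XT_2/c_3}=e^{-R^7D_2/c_3}\enspace.
\]
Together with \eqref{xy}, this gives
\begin{equation}\label{upper}
|P_{k,l}(\bp_p)|\le3\exp\Bigl(\bigl(c_2\log R+2d-\frac{R^7}{2c_3}\bigr)D_2\Bigr)\enspace.
\end{equation}

The coordinates of $\bp_p$ lie in the field $K_p(\alpha,\bb)$, whose degree is at most $c_5\,dR^6$. Suppose that $P_{k,l}(\bp_p)\neq0$. By Lemma~\ref{arith} and Liouville's inequality \cite[Chapter~3]{Wa},
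\[
\log|P_{k,l}(\bp_p)|\ge-c_5\,dR^6\Bigl(\log\Le(P_{k,l})+D_1\h(\alpha)+5D_2\h(\mu_p)+N\h(x_p,y_p)\Bigr)\enspace.
\]
Using Lemma~\ref{arith}, Lemma~\ref{hecke} (i) and \eqref{xy}, we deduce that
\[
\log|P_{k,l}(\bp_p)|\ge-c_6\,dR^6(\log R)\,D_2\enspace.
\]
When $R/(d\log R)$ is large enough, this contradicts \eqref{upper}.
\end{proof}

Since the $P_{k,l}$ have rational coefficients, they also vanish at every conjugate of every $\bp_p$. For each $\mu\in\mathcal{M}_X$, choose one such conjugate whose $\lambda$-coordinate is $\mu$, and let $\Sigma$ be the set of chosen points. All of them satisfy $\lambda\neq0,1$ and $(x,y)\neq(0,0)$.

We apply Proposition~\ref{zeroest} with $S=T_1/8=R^7D_1/8$. We have $S\ge24D_1$, and $D_2\ge24D_1N^2$ holds if $D^*$ is large enough. We obtain
\[
\#\Sigma\le3840\,(128R^{11}+4R^9)\le10^6R^{11}\enspace.
\]
On the other hand, Lemma~\ref{count} gives
\[
\#\Sigma=\#\mathcal{M}_X\ge\frac{R^{12}}{36\,c_4(\log R)^2}\enspace.
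\]
These two bounds are incompatible when $R$ is large. This proves \eqref{goal}, and with it Theorem~\ref{general}.\qed

\subsection{Proof of Theorems~\ref{thm1} and \ref{thm2}}

By Theorem~\ref{general}, $e^{\alpha}$ does not belong to $\Qb\xi_1+\Qb\xi_2$. By Schneider's theorem \cite{Sch}, a non-zero period of an elliptic curve over $\Qb$ and the corresponding quasi-period are linearly independent over $\Qb$; hence so are $\xi_1$ and $\xi_2$. Therefore $e^{\alpha},\xi_1,\xi_2$ are linearly independent over $\Qb$.

For Theorem~\ref{thm2}, take for $E$ the curve $s^2=4t^3-g_2t-g_3$, with $\theta_1=2\,dt/s$ and $\theta_2=-2t\,dt/s$. Take for $\gamma$ the cycle defined by $\omega$. Then $(\xi_1,\xi_2)=(\omega/\pi,\eta/\pi)$.

For Theorem~\ref{thm1}, take $E=E_\lambda$ with the two forms in \eqref{periods}. Take for $\gamma$ the cycle obtained by transporting the cycle in \eqref{periods} along the given path. Then $(\xi_1,\xi_2)=(F(\lambda),G(\lambda))$.\qed

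\subsection{Proof of the corollaries}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor1}}]
Part (i) follows from Theorem~\ref{thm1} and Gauss's formula $M(a,b)=a/F(1-b^2/a^2)$.

For (ii), assume that $j(\tau)$ is algebraic, and choose $\omega$ such that the lattice $\omega(\Z+\Z\tau)$ has algebraic invariants. Then $\Delta(\tau)=(\omega/2\pi)^{12}(g_2^3-27g_3^2)$. If $\Delta(\tau)=e^{\alpha}$ with $\alpha$ algebraic, then $\omega$ is an algebraic multiple of $\pi e^{\alpha/12}$. This contradicts Theorem~\ref{thm2}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor2}}]
Let $\omega'$ be the image of $\omega$ under an endomorphism that is not an integer, and let $\eta'$ be its quasi-period. The ratio $\omega'/\omega$ is algebraic and not real. Since the endomorphism acts on de Rham cohomology over $\Qb$, we have $\eta'\in\Qb\omega+\Qb\eta$. By Legendre's relation, $\omega'\eta-\omega\eta'$ is a non-zero integer multiple of $2\pi i$. Dividing by $\pi\omega$, we find
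\[
\frac1\omega\in\Qb\,\frac{\omega}{\pi}+\Qb\,\frac{\eta}{\pi}\enspace.
\]
By Theorem~\ref{thm2}, $e^{\alpha}\omega$ is transcendental for every $\alpha\in\Qb$. Equivalently, $\log(\beta\omega)$ is transcendental for every non-zero algebraic $\beta$.

Now let $E$ be an elliptic curve with complex multiplication, defined over a number field $K$ over which it has everywhere good reduction. Let $\theta$ be a non-zero invariant differential on $E/K$. For an embedding $\sigma:K\hookrightarrow\C$, let $V_\sigma$ be the covolume of the period lattice of $(E^\sigma,\theta^\sigma)$. The stable Faltings height of $E$ is
\[
\frac{1}{[K:\Q]}\Bigl(\log r-\frac12\sum_\sigma\log V_\sigma\Bigr)
\]
for some positive rational number $r$.

All the curves $E^\sigma$ have complex multiplication by the same imaginary quadratic field. So they are all isogenous to one curve with real algebraic invariants, which has a real period $\omega>0$. Their period lattices are contained in $\Qb\omega$, and hence each $V_\sigma$ is a positive algebraic multiple of $\omega^2$. The height is therefore $-\log(\beta\omega)$ for some positive algebraic $\beta$, and this number is transcendental.
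\end{proof}

\begin{thebibliography}{99}

\bibitem{An1} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{An2} Y.~Andr\'e, \emph{$G$-fonctions et transcendance}, J. Reine Angew. Math. \textbf{476} (1996), 95--125.

\bibitem{An3} Y.~Andr\'e, \emph{S\'eries Gevrey de type arithm\'etique, I. Th\'eor\`emes de puret\'e et de dualit\'e}, Ann. of Math. \textbf{151} (2000), 705--740.

\bibitem{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{BW} C.~Bertolin and M.~Waldschmidt, \emph{Variations on Schanuel's Conjecture for elliptic and quasi-elliptic functions I: the split case}, Hardy--Ramanujan J. \textbf{48} (2025).

\bibitem{Beu} F.~Beukers, \emph{A refined version of the Siegel--Shidlovskii theorem}, Ann. of Math. \textbf{163} (2006), 369--379.

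\bibitem{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to diophantine inequalities in values of $G$-functions}, in: Lecture Notes in Math. \textbf{1135}, Springer, 1985, 9--51.

\bibitem{Ch1} G.~V.~Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Math. Surveys and Monographs \textbf{19}, Amer. Math. Soc., 1984.

\bibitem{Ch2} G.~V.~Chudnovsky, \emph{On some applications of diophantine approximations}, Proc. Nat. Acad. Sci. U.S.A. \textbf{81} (1984), 1926--1930.

\bibitem{DHK} S.~David, N.~Hirata-Kohno and M.~Kawashima, \emph{Linear independence of values of hypergeometric functions and arithmetic Gevrey series}, arXiv preprint, November 2025.

\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~J.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies \textbf{133}, Princeton Univ. Press, 1994.

\bibitem{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

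\bibitem{FR1} S.~Fischler and T.~Rivoal, \emph{Relations between values of arithmetic Gevrey series, and applications to values of the Gamma function}, J. Number Theory \textbf{261} (2024), 36--54.

\bibitem{FR2} S.~Fischler and T.~Rivoal, \emph{Rational approximations to values of $E$-functions}, arXiv:2312.12043.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Nes} Yu.~V.~Nesterenko, \emph{Modular functions and transcendence questions}, Sb. Math. \textbf{187} (1996), 1319--1348.

\bibitem{Paz} F.~Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory \textbf{15} (2019), 569--584; arXiv:1611.01094.

\bibitem{Ph} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem{Sch} Th.~Schneider, \emph{Arithmetische Untersuchungen elliptischer Integrale}, Math. Ann. \textbf{113} (1937), 1--13.

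\bibitem{Wa} M.~Waldschmidt, \emph{Diophantine approximation on linear algebraic groups}, Grundlehren Math. Wiss. \textbf{326}, Springer, 2000.

\bibitem{Wu} G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\bibitem{Zu} W.~Zudilin, \emph{On rational approximations of values of a certain class of entire functions}, Sb. Math. \textbf{186} (1995), 555--590.

\end{thebibliography}

\end{document}
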